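\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\re}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}^d}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Bl}{\mathfrak{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
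\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Quasiminimality in arbitrary codimension]{Quasiminimal surfaces and John chains in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize quasiminimal cycles modulo $p$ in $\rn$, in every dimension and codimension. A cycle is quasiminimal if and only if its support is Ahlfors regular and small linking cycles can be moved from each of its points to infinity through a non-tangential region. In codimension one this is the John condition of David and Semmes. We also prove a converse to their theorem that quasiminimal sets are uniformly rectifiable: every uniformly rectifiable set is contained in an Almgren quasiminimal set of the same dimension, in the same ambient space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A $d$-dimensional surface in $\rn$ is quasiminimal if a compactly supported modification cannot remove much more area than it creates. The notion goes back to Almgren \cite{Alm}. It describes the minimizers of $\int g\,d\HH$ when the weight $g$ is merely bounded above and below. Such surfaces satisfy no Euler--Lagrange equation and no monotonicity formula, and the question is what geometry remains. The basic results are the following.
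\begin{itemize}
\item Quasiminimal sets are Ahlfors regular and rectifiable (Almgren \cite{Alm}).
\item Quasiminimal sets are uniformly rectifiable and have big pieces of Lipschitz graphs (David and Semmes \cite{DS4}; see \cite{D3} for sliding boundary conditions).
\item A separating surface of codimension one is quasiminimal \emph{if and only if} it is Ahlfors regular and bounds a John domain on each side (David and Semmes \cite{DS3}).
\end{itemize}
The last result is a complete description. The John property was extended to finite partitions by David and Pourmohammad \cite{DP}. Labourie and Teplitskaya \cite{LT} obtained the characterization for arbitrary partitions in $\re^2$ and $\re^3$, and the sufficiency of the John condition for partitions in every dimension. All of this concerns codimension one and works with the components of the complement. In higher codimension the complement is connected, and to our knowledge no characterization has been available. Uniform rectifiability is far from being one: the union of a plane and a disjoint sphere is uniformly rectifiable, but the sphere can be removed at no cost.

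Our main result is a characterization in every codimension. In place of a pair of points on opposite sides of the surface we use an $(n-d-1)$-cycle which links it. In place of a pair of John curves we use a \emph{John chain}. This is a homology which carries the cycle from a small neighborhood of a point $x$ of the surface to infinity, and whose distance to the surface stays comparable to its distance to $x$. A more detailed version of the following theorem opens Section \ref{s3}.

\begin{theorem}\label{T1}
Let $1\le d<n$, and let $T\neq0$ be a $d$-cycle in $\rn$ with coefficients in a finite-dimensional vector space over $\mathbb Z/p\mathbb Z$. Then $T$ is quasiminimal (Definition \ref{dqc}) if and only if its support is $d$-regular and, with uniform constants, every point of the support admits at every scale a John chain (Definition \ref{djohn}) which links $T$.
\end{theorem}

Equivalently, the theorem identifies the cycles which minimize area for some weight bounded above and below (Remark \ref{rweight}). For $d=n-1$ and coefficients in $\mathbb Z/2\mathbb Z$ it is the whole-space form of the theorem in \cite{DS3}. Larger coefficient spaces allow surfaces with junctions. We prove somewhat more than is stated: outside a quasiminimal cycle, \emph{every} $(n-d-1)$-cycle starts a John chain.

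Our second result concerns the theorem of \cite{DS4}. It is natural to ask whether lying in a quasiminimal set imposes anything on a regular set beyond uniform rectifiability. It does not.

\begin{theorem}\label{T2}
Let $1\le d<n$ and let $E\subset\rn$ be $d$-regular. Then $E$ is uniformly rectifiable if and only if it is contained in a $d$-dimensional Almgren quasiminimal set $S\subset\rn$ (Definition \ref{dqs}).
\end{theorem}

Both theorems are quantitative. In Theorem \ref{T1} the constants depend on the size of the coefficient space, and we do not treat integer coefficients or infinitely many phases. Theorem \ref{T2} describes the regular subsets of Almgren quasiminimal sets, not these sets themselves.

Linking cycles at every location and scale were introduced by David \cite{D1} as a sufficient condition for uniform rectifiability in higher codimension. Homological analogues of uniform domains appear in work of Alestalo and V\"ais\"al\"a \cite{AV}. Young \cite{Y} used quasiminimality of cycles modulo $\nu$ to decompose cycles into uniformly rectifiable pieces. The closest result to Theorem \ref{T2} is the recent theorem of Hyde, Villa and Violo \cite{HVV} that every uniformly rectifiable set lies in a regular set supporting a Poincar\'e inequality. We do not use that theorem. As in \cite{D2,AS}, our construction uses skeleta of dyadic cubes, and it is organized by the corona decomposition of \cite{DS1}.

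Section \ref{s2} contains definitions and the known results that we use. Theorem \ref{T1} is proved in Section \ref{s3}. There, a cycle which starts no John chain produces by duality a $d$-cycle near the surface; we push this $d$-cycle onto the surface and show that quasiminimality forces it to be almost empty. Theorem \ref{T2} is proved in Section \ref{s4}. The proofs of two elementary lemmas on flat balls are postponed to Appendix \ref{app}.

\section{Preliminaries}\label{s2}

Throughout, $1\le d<n$ and $m=n-d$. We write $N_\rho(A)$ for the closed $\rho$-neighborhood of $A$, $|A|$ for Lebesgue measure, and $tB$ for the concentric dilate of a ball or cube. The letters $c,C$ denote positive constants which depend only on $n$ and on the constants in the hypotheses. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$.

\subsection{Uniform rectifiability and quasiminimal sets}

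A closed set $E\ne\emptyset$ is \emph{$d$-regular} if $\HH(E\cap B(x,r))\approx r^d$ for all $x\in E$ and $r>0$. Such a set carries a system $\dd$ of dyadic cubes. Each $Q\in\dd$ has a length $\ell(Q)$, which is a power of $2$, and a center $x_Q$, with
\[
E\cap B(x_Q,a_0\ell(Q))\subset Q,\qquad \diam Q\le a_1\ell(Q),\qquad 0<a_0\le 1.
\]
A \emph{regime} is a family $\R\subset\dd$ which has a top cube containing all its members, and which contains every cube lying between a member and the top.

A ball $B(z,s)$ with $z\in E$ is \emph{$\delta$-flat} if there is a $d$-plane $P\ni z$ with $E\cap B(z,2s)\subset N_{\delta s}(P)$. We refer to \cite{DS1,DS2} for the equivalent definitions of uniform rectifiability. We need the following facts from there; the second is a standard consequence of the weak geometric lemma.

\begin{theorem}[\cite{DS1,DS2}]\label{tUR}
Let $E$ be uniformly rectifiable and let $\delta>0$.
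\begin{enumerate}
\item[(i)] $\dd$ can be partitioned into bad cubes and regimes as follows. The family $\M$ of bad cubes and top cubes satisfies
$\sum_{Q\in\M,\,Q\subset Q'}\ell(Q)^d\le C_\delta\,\ell(Q')^d$ for all $Q'\in\dd$. For each regime $\R$ there is a rotated graph $\Gamma_\R$ of a $1$-Lipschitz map $\re^d\to\re^m$ such that $Q\subset N_{\delta\ell(Q)}(\Gamma_\R)$ for all $Q\in\R$.
\item[(ii)] Every ball $B(x,r)$, $x\in E$, contains a $\delta$-flat ball of radius at least $c_\delta r$.
\item[(iii)] Every $d$-regular subset of $E$ is uniformly rectifiable.
\end{enumerate}
\end{theorem}

\begin{definition}[Quasiminimal sets]\label{dqs}
Let $S\ne\emptyset$ be closed, with $0<\HH(S\cap B(x,r))<\infty$ for $x\in S$ and $r>0$. We call $S$ \emph{Almgren quasiminimal} with constant $K$ if
\[
\HH(S\cap W)\le K\,\HH(\varphi(S\cap W))
\]
for every Lipschitz map $\varphi:\rn\to\rn$ such that $W=\{y:\varphi(y)\ne y\}$ is bounded.
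\end{definition}

\begin{theorem}[\cite{DS4}]\label{tDS}
An Almgren quasiminimal set is $d$-regular and uniformly rectifiable, with constants depending only on $n$ and $K$.
\end{theorem}

\subsection{Chains and linking numbers}

Let $p$ be a prime, let $\FF=\mathbb Z/p\mathbb Z$, and let $G$ be a finite-dimensional vector space over $\FF$. Every nonzero coefficient is given norm $1$. A \emph{chain} is a flat chain of locally finite mass with coefficients in $\FF$ or $G$; see \cite{Fl,W1,W2} and \cite[4.2.26]{Fe}. Chains are rectifiable. Thus a $d$-chain $Y$ is given by a rectifiable set $E_Y$, an orientation, and a nonzero multiplicity on $E_Y$. Its mass measure is $\|Y\|=\HH\res E_Y$ and its mass is $\MM(Y)$. After choosing a basis, a $G$-chain is a finite list of $\FF$-chains, its \emph{components}.

We use slicing, the homotopy formula, the constancy theorem and the lower semicontinuity of mass. We also use the isoperimetric inequality: a compactly supported $k$-cycle $V$, $k\ge1$, bounds a compactly supported chain of mass at most $C\MM(V)^{(k+1)/k}$.

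A chain is \emph{cubical of mesh $\sigma$} if it is a finite combination of faces of a grid of cubes of side $\sigma$. Its mass is controlled by the number of faces. Let $X$ be a finite union of closed cubes of the grid. Since cellular and Lipschitz homology agree, we have:
\begin{equation}\label{cub}
\begin{minipage}{0.85\textwidth}
every Lipschitz cycle in $X$ is homologous in $X$ to a cubical cycle, and a cubical cycle which bounds in $X$ bounds a cubical chain in $X$.
\end{minipage}
\end{equation}

A \emph{link} is the boundary of a finite polyhedral $m$-chain with coefficients in $\FF$. For $m\ge2$ this is any polyhedral $(m-1)$-cycle. For $m=1$ it is a $0$-chain whose coefficients add up to zero.

Let $Y$ be a $d$-chain and $D$ a polyhedral $m$-chain over $\FF$. For almost every $v\in\rn$ the translate $D+v$ meets $E_Y$ transversally in finitely many points. Counting these with signs and multiplicities gives the intersection number $I(Y,D+v)$. It is additive in $Y$ and in $D$, and it vanishes for almost every $v$ if both are cycles. The area formula, applied to the map $(y,w)\mapsto y-w$, gives
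\begin{equation}\label{kin}
\big|\{v\in B(0,s): I(Y,D+v)\ne0\}\big|\le \MM(D)\,\|Y\|\big(N_s(\spt D)\big).
\end{equation}
If $Y$ is a cycle, $L=\partial D$ and $\dist(\spt L,\spt Y)>s$, then $I(Y,D+v)$ is almost everywhere constant on $B(0,s)$. Its value is the linking number $\lk(Y,L)$. It is unchanged by a homology of $L$ which avoids $\spt Y$, and by a homology of $Y$ which avoids $\spt L$.

\subsection{Quasiminimal cycles and John chains}

\begin{definition}[Quasiminimal cycles]\label{dqc}
A $d$-cycle $T$ over $G$ is \emph{$K$-quasiminimal} if
\[
\HH(E_T\setminus E_{T+Z})\le K\,\HH(E_{T+Z}\setminus E_T)
\]
for every compactly supported $d$-cycle $Z$ over $G$.
\end{definition}

\begin{remark}\label{rweight}
Suppose that $T$ minimizes $\int_{E_T}g\,d\HH$ under such perturbations, where $1\le g\le K$ is a Borel function. Then $T$ is $K$-quasiminimal. Conversely, a $K$-quasiminimal cycle is a minimizer for the weight equal to $1$ on $E_T$ and to $K$ elsewhere.
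\end{remark}

\begin{definition}[John chains]\label{djohn}
Let $S$ be closed, $x\in S$, $r>0$ and $\lambda\ge2$. Put
\[
\Omega_\lambda(x,r)=\{y\in B(x,\lambda r):\dist(y,S)>r/\lambda\}.
\]
A \emph{John chain} at $(x,r)$ with constant $\lambda$ consists of links $L_k$ and polyhedral $m$-chains $A_k$, $k\ge0$, such that
\[
\partial A_k=L_{k+1}-L_k,\qquad \spt L_k\cup\spt A_k\subset\Omega_\lambda(x,2^kr).
\]
We say that it \emph{starts} at $L_0$. If $S=\spt T$, we say that it \emph{links} $T$ when $\lk(T,L_0)\ne0$.
\end{definition}

\begin{remark}
Let $m=1$ and $G=\mathbb Z/2\mathbb Z$, so that $T$ is the boundary of a set $U$. If a John chain links $T$, then $L_0$ has an odd number of points in $U$ and an odd number outside $U$. Hence $\sum_kA_k$ contains, on each side of $T$, a curve which runs to infinity in the region $\dist(y,S)\gtrsim|y-x|$. These are the usual John curves.
\end{remark}

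\subsection{Flat balls}

Let $S$ be uniformly rectifiable, and let $B=B(z,s)$ be an $\eta^2$-flat ball for $S$, with plane $P$. We always assume that $\eta$ is smaller than a dimensional constant. Let $J$ be an $m$-cube of side $s/n$, centered at $z$ and orthogonal to $P$, and put $L_B=\partial J$. Then $J\subset B(z,s/2)$, and $L_B$ has distance at least $s/(4n)$ from $S$. In the next two lemmas $C$ does not depend on $\eta$.

\begin{lemma}\label{lclose}
Let $Y$ be a $d$-cycle over $\FF$ with $\spt Y\cap B\subset N_{2\eta^2s}(P)$ and $\lk(Y,L_B)=0$. Then there are $t\in((1-\eta)s,s)$ and a $d$-chain $R$ supported in $B$ such that $Y\res B(z,t)-R$ is a cycle and $\MM(R)\le C\eta\|Y\|(B)$.
\end{lemma}

\begin{lemma}\label{lcover}
There is $\kappa(\eta)>0$ with the following property. For $x\in S$ and $0<h\le r$ there are finitely many disjoint $\eta^2$-flat balls $B_i\subset B(x,2r)$, with radii in $[\kappa(\eta)h,h]$, such that
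\[
\HH\Big(S\cap B(x,r)\setminus\bigcup_i(1-2\eta)B_i\Big)\le C\eta r^d.
\]
\end{lemma}

\section{Proof of Theorem \ref{T1}}\label{s3}

We prove the following more detailed statement.

\smallskip
\noindent{\it Let $T\ne0$ be a $d$-cycle over $G$ and let $S=\spt T$. The following are equivalent, with constants which depend only on each other, on $n$ and on $\#G$.
\begin{enumerate}
\item[(a)] $T$ is quasiminimal.
\item[(b)] $S$ is $d$-regular, and there is $\lambda$ such that for all $x\in S$ and $r>0$ some John chain at $(x,r)$ with constant $\lambda$ links $T$.
\item[(c)] $S$ is $d$-regular, and there is $\lambda_0$ such that every $\Omega_{\lambda_0}(x,r)$ contains a link $L$ with $\lk(T,L)\ne0$. Moreover, for every $\lambda$ there is $\lambda'$ such that every link in any $\Omega_\lambda(x,r)$ starts a John chain at $(x,r)$ with constant $\lambda'$.
\end{enumerate}}
\smallskip

Clearly (c) implies (b). We show that (b) implies (a), and then that (a) implies (c).

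\subsection{John chains imply quasiminimality}

Assume (b). Let $Z$ be a compactly supported cycle, and put
\[
T'=T+Z,\qquad \nu=\|Z\|\res(\rn\setminus S)=\|T'\|\res(\rn\setminus S).
\]

\begin{lemma}\label{lwit}
There is $\gamma>0$, depending only on $n$ and $\lambda$, with the following property. If $x\in S$ and $r^{-d}\|T'\|(B(x,r))\to0$ as $r\to0$, then $\nu(B(x,\rho))>\gamma\rho^d$ for some $\rho>0$.
\end{lemma}

The lemma implies (a). Indeed, its hypothesis holds at almost every point of $E_T\setminus E_{T'}$, and the radii it provides are bounded because $\nu$ is finite. The $5r$-covering lemma gives disjoint balls $B_i$ of this kind such that the $5B_i$ cover almost all of $E_T\setminus E_{T'}$. Therefore
\begin{equation}\label{vit}
\HH(E_T\setminus E_{T'})\le\sum_i\HH(S\cap5B_i)\le\frac C\gamma\sum_i\nu(B_i)\le\frac C\gamma\,\HH(E_{T'}\setminus E_T).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lwit}]
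Suppose that $\nu(B(x,\rho))\le\gamma\rho^d$ for all $\rho$. Take a John chain at $(x,r)$ with $g=\lk(T,L_0)\ne0$, where $r$ is small, and put $r_k=2^kr$.

We first arrange bounds for the masses. Use dyadic grids of mesh $\sigma_k=2^k\sigma_0$, where $\sigma_0$ is comparable to $r/\lambda$ with a small dimensional constant. By \eqref{cub}, replace each $L_k$ by a cubical link of mesh $\sigma_k$ which is homologous to it within the cubes that it meets. The difference of two consecutive new links is cubical of mesh $\sigma_k$, and it bounds within distance $C\sigma_k$ of $\spt L_k\cup\spt A_k$. By \eqref{cub} again, we may take $A_k$ cubical. The new chain has constant $2\lambda$, the same $g$, and
\[
\MM(L_k)\lesssim r_k^{m-1},\qquad \MM(A_k)\lesssim r_k^m.
\]
Let $D_k$ be the cone over $L_k$ with vertex $x$, so that $\MM(D_k)\lesssim r_k^m$.

The support of $Z$ may meet $L_k$, so we use random translates. Let $s_k=r_k/(100\lambda)$, let $V_k$ be independent random vectors, uniformly distributed in $B(0,s_k)$, and put $X_k=I(Z,D_k+V_k)$. Almost surely $X_0=I(T',D_0+V_0)-g$. By \eqref{kin}, the first term is nonzero with probability at most $Cr^{-d}\|T'\|(B(x,3\lambda r))$. Hence, if $r$ is small enough,
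\begin{equation}\label{start}
\PP(X_0=-g)\ge1/2.
\end{equation}

Fix $k$ and $|w|<3s_k$. Add to $A_k$ the chain swept out by $L_{k+1}$ under translation from $0$ to $w$. The result $A_k^w$ has mass at most $Cr_k^m$ and the same boundary as $(D_{k+1}+w)-D_k$. Thus
\[
I(Z,D_{k+1}+w+v)-I(Z,D_k+v)=I(Z,A_k^w+v)\quad\text{for a.e. }v.
\]
The $s_k$-neighborhood of $\spt A_k^w$ lies in $B(x,5\lambda r_k)\setminus S$, where $\|Z\|=\nu$. By \eqref{kin}, the right side is nonzero only on a subset of $B(0,s_k)$ of measure at most $C\gamma r_k^n$. Integrating in $w$, we get $\PP(X_k\ne X_{k+1})\le C\gamma\le1/4$ if $\gamma$ is small. By independence,
\[
\PP(X_k=-g)\,\PP(X_{k+1}\ne-g)\le1/4.
\]
Together with \eqref{start}, this gives $\PP(X_k=-g)\ge1/2$ for all $k$.

For large $k$, however, $Z$ bounds in $B(x,r_k/(4\lambda))$, and this ball does not meet $L_k+V_k$. Then $X_k=0$ almost surely, a contradiction.
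\end{proof}

\subsection{Preliminary observations}

For the rest of this section $T$ is $K$-quasiminimal, and constants depend only on $n$, $K$ and $\#G$. We use quasiminimality through the fact that no compactly supported cycle can lie mostly on $T$.

\begin{lemma}\label{lbasic}
Let $K_1=1+K\#G$. Every compactly supported $d$-cycle $Y$ over $\FF$ satisfies
\[
\MM(Y)\le K_1\|Y\|(\rn\setminus E_T).
\]
\end{lemma}
\begin{proof}
At almost every point of $E_Y\cap E_T$ the two tangent planes agree, and there is $g\in G$ for which the multiplicity of $T+gY$ vanishes. One value of $g$ works on a fraction at least $1/\#G$ of this set. Definition \ref{dqc} with $Z=gY$ gives $\HH(E_Y\cap E_T)\le K\#G\,\HH(E_Y\setminus E_T)$.
\end{proof}

\begin{lemma}\label{lclear}
There is $\theta>0$ such that every $d$-cycle $Y$ over $\FF$ with $\|Y\|(B(x,2r))\le\theta r^d$ satisfies
\[
\|Y\|(B(x,r))\le2K_1\|Y\|(B(x,2r)\setminus E_T).
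\]
\end{lemma}
\begin{proof}
Put $f(t)=\|Y\|(B(x,t))$ and $e=\|Y\|(B(x,2r)\setminus E_T)$. Suppose that $f(r)>2K_1e$. For almost every $t\in(r,2r)$, the boundary of $Y\res B(x,t)$ has mass at most $f'(t)$.

If $d\ge2$, fill this boundary by a chain $R$ with $\MM(R)\le Cf'(t)^{d/(d-1)}$. Lemma \ref{lbasic}, applied to $Y\res B(x,t)-R$, gives $f(t)\le K_1e+(K_1+1)\MM(R)$. Hence $f(t)\le Cf'(t)^{d/(d-1)}$. If $d=1$, Lemma \ref{lbasic} shows that the boundary is not zero, so $f'(t)\ge1$.

In both cases $(f^{1/d})'\ge c$ almost everywhere on $(r,2r)$. Since $f$ is nondecreasing, $f(2r)\ge(cr)^d$. Take $\theta<c^d$.
\end{proof}

\begin{lemma}\label{lreg}
We have $\HH(S\setminus E_T)=0$, and $S$ is $d$-regular and uniformly rectifiable. There is $\eta_0>0$ such that $\lk(T,L_B)\ne0$ for every $\eta^2$-flat ball $B$ with $\eta\le\eta_0$.
\end{lemma}
\begin{proof}
If $Y$ is a component of $T$, then $E_Y\subset E_T$. So Lemma \ref{lclear} gives
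\begin{equation}\label{low}
\|Y\|(B(z,2r))>\theta r^d\qquad\text{for } z\in\spt Y,\ r>0.
\end{equation}
Thus $\|T\|$ has positive density at every point of $S$, and $\HH(S\setminus E_T)=0$. From now on we take $E_T=S$.

Let $\varphi$ and $W$ be as in Definition \ref{dqs}. Then $\varphi_\#T-T$ is a compactly supported cycle, and $E_{\varphi_\#T}\subset(S\setminus W)\cup\varphi(S\cap W)$ up to a null set. Definition \ref{dqc} gives
\[
\HH\big((S\cap W)\setminus\varphi(S\cap W)\big)\le K\HH(\varphi(S\cap W)).
\]
Hence $S$ is Almgren quasiminimal with constant $K+1$, and Theorem \ref{tDS} applies.

Finally, suppose that $B=B(z,s)$ is $\eta^2$-flat and $\lk(T,L_B)=0$. Choose a component $Y$ of $T$ with $z\in\spt Y$. Lemmas \ref{lclose} and \ref{lbasic} give $\|Y\|(B(z,t))\le(K_1+1)\MM(R)\le C\eta s^d$. For small $\eta$ this contradicts \eqref{low}.
\end{proof}

By Theorem \ref{tUR}(ii), this proves the first sentence of (c).

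\subsection{Moving a link to the next scale}

Let $\Lambda_0\ge31\sqrt n$ be a power of $2$ depending only on $n$. In the next proposition it is essential that $\eps_0$ does not depend on $\eps$.

\begin{proposition}\label{pstep}
There is $\eps_0\in(0,1)$ such that for every $\eps\in(0,1)$ there is $\eps'>0$ with the following property. Let $x\in S$, and let $L$ be a link in $B(x,r)$ with $\dist(\spt L,S)>\eps r$. Then there are a link $L'$ and a polyhedral chain $A$, both in $B(x,\Lambda_0r)$, such that
\[
\partial A=L'-L,\qquad\dist(\spt L',S)>\eps_0r,\qquad\dist(\spt A,S)>\eps'r.
\]
\end{proposition}

\begin{proof}
We may assume $x=0$ and $r=1$. The parameters are chosen in the following order. First comes a small $\eta_1\le\eta_0$, independent of $\eps$, and we set
\[
\eps_0=\eta_1^2\kappa(\eta_1)/2.
\]
Next come a small $\eta\le\eta_1$, depending on $\eps$, and $h=\min(\eps_0,\eps/4)$. Last comes a power of two $\sigma$, much smaller than $\eta^2\kappa(\eta)h$. The constants $C$ depend on none of these.

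By \eqref{cub} we may assume that $L$ is cubical, with a dyadic mesh comparable to $\eps$, that it lies in $B(0,2)$, and that $\dist(\spt L,S)>0.9\,\eps$. The cone $D$ over $L$ with vertex $0$ has mass at most a constant $C_\eps$. Note that $L$ is also cubical of mesh $\sigma$.

Consider the grid of mesh $\sigma$ in $\mathcal Q=[-30,30]^n$. Let $X'$ be the union of its closed cubes which do not meet $N_\sigma(S)$, and $X\subset X'$ the union of those which do not meet $N_{\eps_0}(S)$. Then $\spt L\subset X'$. It suffices to show that $L$ is the sum of a cubical chain in $X$ and the boundary of a cubical chain in $X'$, because the first summand is then automatically a link. Suppose that this is false.

\smallskip
\noindent{\bf Step 1: a dual cycle.}
By linear algebra there is an $\FF$-linear functional $\alpha$ on the cubical $(m-1)$-chains of $\mathcal Q$ such that $\alpha(L)\ne0$, while $\alpha$ vanishes on chains in $X$ and on boundaries of chains in $X'$. For a face $\tau$, let $\tau^*$ be the dual face in the grid translated by $(\sigma/2,\dots,\sigma/2)$, oriented to meet $\tau$ positively. Put
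\[
U=\sum_\tau\alpha(\tau)\,\tau^*,\qquad Z=\partial U,
\]
where $\tau$ runs over the $(m-1)$-faces in $\mathcal Q$. So $U$ has dimension $d+1$, and $Z$ is a compactly supported $d$-cycle. For an $m$-face $\omega$ in $\mathcal Q$, the coefficient of $\omega^*$ in $Z$ is $\pm\alpha(\partial\omega)$. Consequently
\begin{equation}\label{Zprop}
\spt U\subset N_{2\eps_0}(S),\qquad \spt Z\cap B(0,29)\subset N_{C\sigma}(S),\qquad \lk(Z,L)=\pm\alpha(L)\ne0.
\end{equation}
Counting faces and using the lower regularity of $S$, we also have
\begin{equation}\label{Zmass}
\|Z\|(O)\le C\,\HH(S\cap N_{C\sigma}(O))\qquad\text{for Borel sets }O\subset B(0,28).
\end{equation}

\noindent{\bf Step 2: pushing the cycle onto $S$.}
Apply Lemma \ref{lcover} to $B(0,10)$ with parameters $\eta$ and $h$. We obtain balls $B_i=B(z_i,s_i)\subset B(0,20)$ with planes $P_i$. By the choice of $\sigma$, we have $\spt Z\cap B_i\subset N_{2\eta^2s_i}(P_i)$ and $\|Z\|(B_i)\le Cs_i^d$.

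By Lemma \ref{lreg}, $\lk(T,L_{B_i})\ne0$. Choose a linear map $G\to\FF$ which sends this element to $\lk(Z,L_{B_i})$, and let $T_i$ be the image of $T$ under this map. Then $T_i$ is a cycle over $\FF$ carried by $S$, and $\lk(Z-T_i,L_{B_i})=0$. Lemma \ref{lclose} provides cycles
\[
Y_i=(Z-T_i)\res B(z_i,t_i)-R_i,\qquad \spt Y_i\subset B_i,\qquad \MM(R_i)\le C\eta s_i^d.
\]
Put
\[
Z'=Z-\sum_iY_i=Z\res\Big(\rn\setminus\bigcup_iB(z_i,t_i)\Big)+\sum_i\big(T_i\res B(z_i,t_i)+R_i\big).
\]
We have $t_i>(1-\eta)s_i$, $C\sigma\le\eta s_i$ and $\sum s_i^d\le C$. So \eqref{Zmass} and Lemma \ref{lcover} give
\begin{equation}\label{off}
\|Z'\|(B(0,9)\setminus S)\le C\eta.
\end{equation}
In particular $\|Z'\|(B(0,9))\le C$. Each $Y_i$ bounds in $B_i\subset N_h(S)$. By \eqref{Zprop} we can therefore write $Z'=\partial U'$, where
\begin{equation}\label{Zp}
\spt U'\subset N_{2\eps_0}(S),\qquad\dist(\spt L,\spt Z')>\eps/2,\qquad\lk(Z',L)\ne0.
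\end{equation}

\noindent{\bf Step 3: the new cycle has small mass.}
Apply Lemma \ref{lcover} to $B(0,6)$ with parameter $\eta_1$ and maximal radius $1$, and keep only the balls $B_j'=B(z_j',s_j')$ which meet $B(0,6)$. They lie in $B(0,8)$. Since $2\eps_0\le\eta_1^2s_j'$, the part of $\spt U'$ in $B_j'$ lies within $2\eta_1^2s_j'$ of the plane of $B_j'$. Hence it misses $L_{B_j'}$, and $\lk(Z',L_{B_j'})=0$. Lemmas \ref{lclose} and \ref{lbasic} now give
\[
\|Z'\|\big((1-\eta_1)B_j'\big)\le K_1\|Z'\|(B_j'\setminus S)+C\eta_1\|Z'\|(B_j').
\]
By \eqref{off}, the sum over $j$ is at most $C\eta_1$. The rest of $B(0,6)$ has $\|Z'\|$-measure at most $C\eta_1$, by Lemma \ref{lcover} and \eqref{off}. Thus
\[
\|Z'\|(B(0,6))\le C\eta_1\le3^d\theta,
\]
provided $\eta_1$ is small enough. This fixes $\eta_1$ and $\eps_0$, independently of $\eps$.

\smallskip
\noindent{\bf Step 4: conclusion.}
Lemma \ref{lclear} and \eqref{off} improve the last bound to $\|Z'\|(B(0,3))\le C\eta$. By \eqref{Zp}, $I(Z',D+v)\ne0$ for almost every $v\in B(0,\eps/2)$. So \eqref{kin} gives
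\[
|B(0,\eps/2)|\le\MM(D)\,\|Z'\|(B(0,3))\le CC_\eps\,\eta.
\]
This is false when $\eta$ is small in terms of $\eps$. The proposition follows with $\eps'=\sigma$.
\end{proof}

We can now complete the proof of (c). Let $L^{(0)}$ be a link in $\Omega_\lambda(x,r)$. Apply Proposition \ref{pstep} in $B(x,\lambda r)$ with $\eps=\lambda^{-2}$. Then apply it successively in $B(x,\Lambda_0^j\lambda r)$, $j\ge1$, always with $\eps=\eps_0/\Lambda_0$. We obtain links $L^{(j)}$ and chains $A^{(j)}$ with $\partial A^{(j)}=L^{(j+1)}-L^{(j)}$. Both $L^{(j)}$ and $A^{(j)}$ lie in $B(x,\Lambda_0^{j+1}\lambda r)$, at distance at least $c_\lambda\Lambda_0^jr$ from $S$. Repeat each link $\log_2\Lambda_0$ times, inserting zero chains between the copies. The result is a John chain starting at $L^{(0)}$. Theorem \ref{T1} is proved.

\section{Uniformly rectifiable sets lie in quasiminimal sets}\label{s4}

In this section we prove Theorem \ref{T2}. One direction follows from Theorem \ref{tDS} and Theorem \ref{tUR}(iii). For the other, let $E$ be uniformly rectifiable and apply Theorem \ref{tUR}(i) with $\delta=a_0/4$. All chains now have coefficients in $\mathbb Z/2\mathbb Z$. The letters $I,J$ denote closed dyadic cubes of $\rn$, and $\ell(I)$ is the side length.

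We cannot simply add the graphs $\Gamma_\R$ to $E$, because graphs from many generations may pass through one point. Instead we add only faces of dyadic cubes, whose alignment prevents such a pile-up.

\subsection{Construction of the set}

Fix a large $\Theta=\Theta(n)\ge4$. A \emph{cylinder of radius $\rho$} is a product $D\times B$ of open balls of radii $\rho$ and $2\Theta\rho$, with respect to some orthogonal splitting $\rn=\re^d\times\re^m$. Its \emph{core} is $D\times\frac12B$, and $\pi$ is the projection to $\re^d$.

Let $\R$ be a regime with top $Q_\R$, and put $\ell_\R=\ell(Q_\R)$. As in \cite{DS1}, consider the $1$-Lipschitz function
\[
d_\R(y)=\inf_{Q\in\R}\big(\ell(Q)+\dist(y,Q)\big).
\]
Its zero set is contained in $E\cap\Gamma_\R$. With $b=23\sqrt n+a_1+1$ we have
\[
\{d_\R\le23\sqrt n\,\ell_\R\}\subset B_\R:=B(x_{Q_\R},b\ell_\R).
\]
Choose coordinates in which $\Gamma_\R$ is the graph of $f:\re^d\to\re^m$ and $\pi x_{Q_\R}=0$. For $z\in\Gamma_\R$, let $\C(z,\rho)$ be the cylinder of radius $\rho$ centered at $z$, and let $D(z,\rho)$ be its base. Put $\C_\R=\C((0,f(0)),10b\ell_\R)$, with base $D_\R$.

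Fix a unit vector $e\in\re^m$. Let $\Sigma_\R$ be the image of the boundary of $[-C_1\ell_\R,C_1\ell_\R]^d\times[0,C_1\ell_\R]$ under the map $(u,s)\mapsto(u,f(u)+se)$. This is a bi-Lipschitz sphere, which we also regard as a cycle. We take $C_1$ so large that $\Sigma_\R$ and $\Gamma_\R$ coincide in $B_\R$ and within distance $2\diam\C_\R$ of $\C_\R$.

The maximal cubes $I$ with $10\diam I\le\inf_Id_\R$ cover $\{d_\R>0\}$, and they satisfy
\begin{equation}\label{whit}
9\diam I\le d_\R\le23\diam I\quad\text{on }3I.
\end{equation}
Let $\W_\R$ consist of those which meet $\Sigma_\R$. They have $\ell(I)\lesssim\ell_\R$, and those with $\ell(I)\le\ell_\R$ lie in $B_\R$.

For $Q\in\M$, let $\W_Q$ consist of the cubes of side $\ell(Q)$ which meet $B(x_Q,C_2\ell(Q))$. Here $C_2\ge1$ is so large that this ball contains $\Sigma_\R$ whenever $Q=Q_\R$. Let $\W$ be the union of all the families $\W_\R$ and $\W_Q$.

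Let $q$ be a large integer, chosen below. The \emph{block} $\Bl(I)$ is the union of the $d$-faces of all dyadic cubes of side $2^{-q}\ell(I)$ contained in $3I$. We define
\[
S=E\cup\bigcup_{I\in\W}\Bl(I).
\]

\begin{lemma}\label{lup}
The set $S$ is closed, and $0<\HH(S\cap B(y,\rho))\le C_q\,\rho^d$ for $y\in S$ and $\rho>0$.
\end{lemma}
\begin{proof}
For each $j\in\mathbb Z$, the blocks with $\ell(I)\ge2^j$ form a subcomplex of the $d$-skeleton of the grid of mesh $2^{j-q}$. The remaining blocks lie in $N_{C2^j}(E)$. Hence $S$ is closed, and the blocks with $\ell(I)\ge\rho$ contribute at most $C_q\rho^d$ to $B(y,\rho)$. Positivity is clear.

It remains to show that $\sum\ell(I)^d\lesssim\rho^d$, the sum being over the $I\in\W$ such that $\ell(I)<\rho$ and $3I$ meets $B(y,\rho)$. For the families $\W_Q$ this is the packing condition on $\M$.

For fixed $\R$, the cubes $3I$, $I\in\W_\R$, have bounded overlap by \eqref{whit}, and $\HH(\Sigma_\R\cap3I)\gtrsim\ell(I)^d$. So $\R$ contributes at most $C\min(\rho,\ell_\R)^d$. If it contributes at all, then $d_\R(y)\le C\rho$, so it contains a cube $Q$ with $\ell(Q)+\dist(y,Q)\le C'\rho$. The regimes of this kind with $\ell_\R\le2C'\rho$ are handled by the packing condition. Each of the others contains an ancestor of $Q$ of length comparable to $\rho$. There are boundedly many such cubes near $y$, hence boundedly many such regimes.
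\end{proof}

Next we show that $S$ contains a cycle which follows $\Sigma_\R$ at the scales of $\R$.

\begin{lemma}\label{lY}
Let $M$ be a large power of $2$, and let $q$ be large in terms of $M$. For each regime $\R$ there is a $d$-cycle $Y_\R$ of finite mass, supported in $S$, such that:
\begin{enumerate}
\item[(i)] $Y_\R$ is homologous to $\Sigma_\R$ in $N_{\sqrt n\,\ell_\R/M}(\Sigma_\R)$;
\item[(ii)] $\dist(y,\Sigma_\R)\le\sqrt n\,d_\R(y)/M$ for $y\in\spt Y_\R$;
\item[(iii)] $\spt Y_\R\cap\operatorname{int}(3I)\subset\Bl(I)$ for $I\in\W_\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $2^{-k_0}=\ell_\R/M$. For $k\ge k_0$, let $X_k$ be the union of the dyadic cubes of side $2^{-k}$ which meet $\Sigma_\R$. There are at most $C(2^k\ell_\R)^d$ of them, and $X_{k+1}\subset X_k$. By \eqref{cub}, $\Sigma_\R$ is homologous in $X_k$ to a cubical cycle $P_k$ of mesh $2^{-k}$. Also $P_k+P_{k+1}=\partial H_k$, where $H_k$ is cubical of mesh $2^{-k-1}$ and supported in $X_k$.

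Let $H_k'$ be the sum of those faces of $H_k$ on which $\inf d_\R<M2^{-k}$. Since $\MM(H_k')\lesssim2^{-k}\ell_\R^d$, the series
\[
Y_\R=P_{k_0}+\sum_{k\ge k_0}\partial H_k'
\]
converges in the flat norm, and (i) holds.

Let $y\in X_{k_0}$ with $d_\R(y)>0$, and let $j\ge k_0$ be the first index with $M2^{-j}\le d_\R(y)$. Since $d_\R(y)\lesssim\ell_\R$, we have $2^{-j}\approx d_\R(y)/M$. For $k<j$ we have $H_k'=H_k$ near $y$. For $k>j$ the chain $H_k'$ is supported in $\{d_\R\le\frac34d_\R(y)\}$. Therefore
\[
Y_\R=P_j+\partial H_j'\quad\text{near }y.
\]
So if $y\in\spt Y_\R$, then $y$ lies in $X_j$ and in the $d$-skeleton of mesh $2^{-j-1}$. This gives (ii) and, by \eqref{whit}, also (iii) once $2^q\ge CM$. A point of $\Sigma_\R$ nearest to $y$ belongs to some $I\in\W_\R$, and $y\in\operatorname{int}(3I)$ by (ii) and \eqref{whit}. Hence $y\in S$. Points with $d_\R(y)=0$ lie in $E\cap\Sigma_\R$, so they satisfy (ii) and belong to $S$.

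The same computation shows that near any point the partial sum $P_{k_0}+\sum_{k_0\le i<k}\partial H_i'$ agrees with $P_k$ or with $Y_\R$. Its support thus lies in $\spt P_k\cup(S\cap X_{k_0})$. By Lemma \ref{lup} the partial sums have bounded mass, so $Y_\R$ has finite mass.
\end{proof}

Call a pair $(z,\rho)$ \emph{admissible} for $\R$ if
\[
z\in\Gamma_\R\cap B_\R,\qquad 0<\rho\le8b\ell_\R,\qquad d_\R(z)\le230\sqrt n\,\Theta\rho.
\]
Then $\C(z,\rho)\subset\C_\R$. If $M$ is large enough, we have
\begin{equation}\label{core}
\spt Y_\R\cap\C_\R\cap\pi^{-1}(D(z,\rho))\subset\text{the core of }\C(z,\rho).
\end{equation}
Indeed, let $y$ belong to the left side and put $y^*=(\pi y,f(\pi y))$. By (ii),
\[
|y-y^*|\le2\dist(y,\Gamma_\R)\le\frac{2\sqrt n}M\big(d_\R(y^*)+|y-y^*|\big),
\]
and $d_\R(y^*)\le C\rho$. Hence $|y-y^*|\le\rho$, which gives \eqref{core}. Moreover, by (i) and because a $(d+1)$-chain projects to zero in $\re^d$,
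\begin{equation}\label{deg}
\pi_\#(Y_\R\res\C_\R)=[D_\R].
\end{equation}
We fix $M$ accordingly. We then fix $q$ so large that Lemma \ref{lY} holds and that $2^q$ exceeds the ratios of side lengths in Steps 3 and 4 below, which do not depend on $q$. From now on constants may depend on $M$ and $q$.

\subsection{A dichotomy}

Let $\varphi$ and $W$ be as in Definition \ref{dqs}, and put $\Phi=\varphi(S\cap W)$. The set $W$ is open and $\HH(\Phi)<\infty$. We identify $d$-chains modulo $2$ in $\re^d$ with measurable sets.

\begin{lemma}\label{ldich}
Let $Y$ be a cycle with compact support in $S$. Let $\C=D\times B$ be a cylinder whose core contains $\spt Y\cap\C$, and put $F=\pi_\#(Y\res(\C\setminus W))$. Then
\[
\min(|F|,|D\setminus F|)\le C\,\HH(\Phi\cap\C).
\]
\end{lemma}
\begin{proof}
The chain $Y'=\varphi_\#Y$ is a cycle, and $Y'=Y\res W^c+R$ with $\|R\|\le\HH\res\Phi$. Let $\rho$ be the radius of $\C$. In the part of $\C$ outside the core we have $Y'=R$. So there is $t\in(1/2,1)$ such that the slice of $Y'$ on $D\times\partial(tB)$ has mass at most $C\rho^{-1}\HH(\Phi\cap\C)$. This number bounds the perimeter in $D$ of the set $F'=\pi_\#(Y'\res(D\times tB))$. By the Poincar\'e inequality,
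\[
\min(|F'|,|D\setminus F'|)\le C\HH(\Phi\cap\C).
\]
Finally, $|F\triangle F'|\le\|R\|(\C)\le\HH(\Phi\cap\C)$.
\end{proof}

\subsection{Proof of quasiminimality}

We claim that there is $\gamma>0$ such that for almost every $x\in S\cap W$ some $\rho>0$ satisfies $\HH(\Phi\cap B(x,\rho))>\gamma\rho^d$. The covering argument \eqref{vit} and Lemma \ref{lup} then give $\HH(S\cap W)\le C\gamma^{-1}\HH(\Phi)$, which is Theorem \ref{T2}.

By the packing condition, almost every point of $E$ lies in only finitely many cubes of $\M$ of length at most $1$. All small cubes containing such a point belong to one regime. So it suffices to consider a point $x\in S\cap W$ which lies in a block or satisfies $d_\R(x)=0$ for some $\R$. Suppose that
\begin{equation}\label{small}
\HH(\Phi\cap B(x,\rho))\le\gamma\rho^d\qquad\text{for all }\rho>0.
\end{equation}
We will find arbitrarily large blocks which lie mostly in $W$. This is impossible, since $\HH(S\cap W)<\infty$.

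A set $\Delta$ of finite positive measure is called \emph{moved} if more than half of it lies in $W$, and \emph{fixed} otherwise. Its \emph{defect} is $\min(\HH(\Delta\cap W),\HH(\Delta\setminus W))$. The following is immediate:
\begin{equation}\label{same}
\begin{minipage}{0.85\textwidth}
if the defects of $\Delta$ and $\Delta'$ add up to less than $\HH(\Delta\cap\Delta')$, then both sets are moved or both are fixed.
\end{minipage}
\end{equation}
We call a cube or cylinder \emph{close} if its distance to $x$ is at most $\Lambda$ times its diameter. All cubes and cylinders to which Steps 1 and 2 are applied below are close, for a constant $\Lambda$ which depends only on the constants already chosen. We take $\gamma$ small in terms of $\Lambda$.

\smallskip
\noindent{\bf Step 1: blocks.}
Let $I\in\W$ be close, and put $s=2^{-q}\ell(I)$. Let $\tau$ be a $(d+1)$-face of one of the cubes defining $\Bl(I)$, so that $\partial\tau\subset\Bl(I)$. For $y\in\partial\tau$ and $\rho\le cs$, there is a cylinder $\C$ of radius $\rho$ centered at $y$ in which $\partial\tau$ is a $\Theta$-Lipschitz graph over the base. This is the only condition on $\Theta$, and the splitting can be taken to depend only on $\tau$ and $y$. By Lemma \ref{ldich}, the piece $\partial\tau\cap\C$ has defect at most $C\HH(\Phi\cap\C)$.

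The block can be covered by boundedly many pieces of radius $cs$, in such a way that any two are joined by a sequence of pieces with consecutive overlaps of measure at least $c's^d$. By \eqref{small} and \eqref{same}, these pieces are all moved or all fixed. Hence $\Bl(I)$ has defect at most $C\gamma\ell(I)^d$. We call $I$ moved or fixed according to its block.

If $x\in\Bl(I)$, then $I$ is moved. Indeed, the pieces centered at $x$ of radii $\rho=2^{-i}cs$ have defects at most $C\gamma\rho^d$, and the small ones are contained in $W$. By \eqref{same} they are all moved, and so is the block.

If $I,J\in\W$ intersect and $\ell(J)\le\ell(I)\le2^q\ell(J)$, then both blocks contain the $d$-faces of $J$. So if $I$ and $J$ are close, they are both moved or both fixed. In particular, if $Q\in\M$ and $\dist(x,Q)\lesssim\ell(Q)$, then the cubes of $\W_Q$ are all moved or all fixed. In the first case we say that $Q$ is moved.

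\smallskip
\noindent{\bf Step 2: climbing a regime.}
Let $\R$ be a regime, and put $F_\R=\pi_\#(Y_\R\res(\C_\R\setminus W))$. For discs in $D_\R$ we define moved, fixed and defect as before, with $D_\R\setminus F_\R$ in place of $W$. Then \eqref{same} still holds. By \eqref{core} and Lemma \ref{ldich}, if $(z,\rho)$ is admissible and $\C(z,\rho)$ is close, then $D(z,\rho)$ has defect at most $C\gamma\rho^d$.

Let $I\in\W_\R$ with $\ell(I)\le\ell_\R$. Pick $z_I\in I\cap\Gamma_\R$ and put $\rho_I=\ell(I)/(10\Theta)$ and $D_I=D(z_I,\rho_I)$. By \eqref{whit} the pair $(z_I,\rho_I)$ is admissible, and $\C(z_I,\rho_I)\subset\operatorname{int}(3I)$. From \eqref{core}, \eqref{deg} and Lemma \ref{lY}(iii) we get
\[
|D_I\cap F_\R|\le\HH(\Bl(I)\setminus W),\qquad|D_I\setminus F_\R|\le\HH(\Bl(I)\cap W).
\]
Hence a close cube $I$ of this kind is moved if and only if $D_I$ is moved.

Now suppose that $(z,\rho)$ is admissible, $|x-z|\lesssim\rho$, and $D(z,\rho)$ is moved. We show that $Q_\R$ is moved. Doubling the radius repeatedly and using \eqref{same}, we find that $D(z,\rho')$ is moved for some $\rho'\in(4b\ell_\R,8b\ell_\R]$. By continuity there is a point of $\Gamma_\R$ at which $d_\R=10\sqrt n\,\ell_\R$. By \eqref{whit} it lies in a cube $J\in\W_\R$ with $\ell_\R/4\le\ell(J)\le\ell_\R$. Since $D_J\subset D(z,\rho')$, the disc $D_J$ is moved, and so is $J$. As $J$ meets a cube of $\W_{Q_\R}$, Step 1 shows that $Q_\R$ is moved.

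\smallskip
\noindent{\bf Step 3: a first moved cube.}
We find a moved $Q\in\M$ with $\dist(x,Q)\lesssim\ell(Q)$.

If $d_\R(x)=0$, then $(x,\rho)$ is admissible and $\C(x,\rho)\subset W$ for small $\rho$. By \eqref{core} the disc $D(x,\rho)$ is moved, so $Q_\R$ is moved by Step 2.

Otherwise $x\in\Bl(I)$ for some $I\in\W$, and $I$ is moved by Step 1. If $I\in\W_Q$, then $Q$ is moved. If $I\in\W_\R$ and $\ell(I)\le\ell_\R$, then $D_I$ is moved, and so is $Q_\R$ by Step 2. If $I\in\W_\R$ and $\ell(I)>\ell_\R$, then $I$ meets a cube of $\W_{Q_\R}$ of comparable size, so again $Q_\R$ is moved.

\smallskip
\noindent{\bf Step 4: passing to a larger cube.}
Let $Q\in\M$ be moved, and let $\widehat Q$ be its parent in $\dd$. We find a moved cube $Q'\in\M$ with $Q'\supset\widehat Q$. Note that $\dist(x,Q')\le\dist(x,Q)$, so the constant $\Lambda$ does not deteriorate when this step is repeated.

If $\widehat Q\in\M$, then a cube of $\W_Q$ meets a cube of $\W_{\widehat Q}$, and we take $Q'=\widehat Q$.

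Otherwise $\widehat Q$ belongs to a regime $\R$, and $Q\notin\R$. A cube of $\R$ of length at most $\ell(Q)$ must be disjoint from $Q$, since otherwise $Q$ would belong to $\R$. Hence
\[
a_0\ell(Q)\le d_\R(x_Q)\le2\ell(Q).
\]
By our choice of $\delta$ there is $z\in\Gamma_\R$ with $|z-x_Q|\le a_0\ell(Q)/2$. Then $d_\R(z)\approx\ell(Q)$, and $z$ lies in a cube $I\in\W_\R$ with $\ell(Q)\lesssim\ell(I)\le\ell(Q)$. This cube meets a cube of $\W_Q$, so it is moved. By Step 2, $D_I$ is moved, and so is $Q'=Q_\R$.

\smallskip
Steps 3 and 4 produce moved blocks of arbitrarily large size. This contradiction shows that \eqref{small} fails, and Theorem \ref{T2} is proved.

\begin{remark}
Almgren quasiminimal sets cannot be replaced in Theorem \ref{T2} by supports of quasiminimal cycles. By Lemmas \ref{lbasic} and \ref{lreg}, such a support never contains a round $d$-sphere.
\end{remark}

\appendix
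\section{Proofs of Lemmas \ref{lclose} and \ref{lcover}}\label{app}

\begin{proof}[Proof of Lemma \ref{lclose}]
By slicing, there is $t\in((1-\eta)s,s)$ such that $V=\partial(Y\res B(z,t))$ has mass at most $\|Y\|(B)/(\eta s)$. Let $\pi$ be the orthogonal projection onto $P$. On $N_{2\eta^2s}(P)\cap\partial B(z,t)$ the map
\[
\psi(y)=z+t\,\frac{\pi y-z}{|\pi y-z|}
\]
is $2$-Lipschitz and moves points by at most $C\eta^2s$. The linear homotopy between the identity and $\psi$ gives a chain $R$ with
\[
\partial R=V-\psi_\#V,\qquad\MM(R)\le C\eta^2s\,\MM(V)\le C\eta\|Y\|(B).
\]
It is supported in the convex set $X=N_{2\eta^2s}(P)\cap\overline{B(z,t)}$, away from $\overline{B(z,s/2)}$.

The chain $\psi_\#V$ is a boundary supported in the sphere $P\cap\partial B(z,t)$. By the constancy theorem it equals $a\,\partial[\Delta]$, where $\Delta=P\cap B(z,t)$ and $a\in\FF$. Hence $Y\res B(z,t)-R-a[\Delta]$ is a cycle. It bounds in $X$, which does not meet $L_B$, so its intersection number with $J$ is zero. That number equals $\lk(Y,L_B)\pm a$. Thus $a=0$.
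\end{proof}

\begin{proof}[Proof of Lemma \ref{lcover}]
We select the balls in rounds. At the beginning of a round, put
\[
O=S\cap B(x,r)\setminus\bigcup_i(1+\eta)B_i,
\]
the union being over the balls selected so far. Stop if $\HH(O)\le\eta r^d$. Otherwise let $\rho$ be $\eta/2$ times the smallest radius selected so far, with $\rho=h$ in the first round. Take a maximal $2\rho$-separated set of points $y\in O$. The balls $B(y,\rho)$ lie in $B(x,2r)$ and are disjoint from each other and from the earlier balls. In each of them select an $\eta^2$-flat ball of radius at least $c_\eta\rho$, using Theorem \ref{tUR}(ii).

By regularity, the new balls contain a part of $S$ of measure at least $c_\eta'\HH(O)\ge c_\eta'\eta r^d$. Since $\HH(S\cap B(x,2r))\lesssim r^d$, the number of rounds is bounded in terms of $\eta$. This gives the lower bound $\kappa(\eta)h$ for the radii.

Let $s_i$ be the radius of $B_i$. By flatness, $S\cap(1+\eta)B_i\setminus(1-2\eta)B_i$ lies within $C\eta s_i$ of a $(d-1)$-sphere of radius $s_i$. It is covered by $C\eta^{1-d}$ balls of radius $\eta s_i$, so its measure is at most $C\eta s_i^d$. Since $\sum s_i^d\lesssim r^d$, the lemma follows.
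\end{proof}

\begin{thebibliography}{HVV}

\bibitem[AV]{AV} P. Alestalo and J. V\"ais\"al\"a, \emph{Uniform domains of higher order III}, Ann. Acad. Sci. Fenn. Math. \textbf{22} (1997).

\bibitem[Alm]{Alm} F. J. Almgren, \emph{Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints}, Mem. Amer. Math. Soc. \textbf{4} (1976), no. 165.

\bibitem[AS]{AS} J. Azzam and R. Schul, \emph{An analyst's traveling salesman theorem for sets of dimension larger than one}, Math. Ann. \textbf{370} (2018).

\bibitem[D1]{D1} G. David, \emph{Morceaux de graphes lipschitziens et int\'egrales singuli\`eres sur une surface}, Rev. Mat. Iberoamericana \textbf{4} (1988).

\bibitem[D2]{D2} G. David, \emph{Hausdorff dimension of uniformly non flat sets with topology}, Publ. Mat. \textbf{48} (2004), 187--225.

\bibitem[D3]{D3} G. David, \emph{Local regularity properties of almost- and quasiminimal sets with a sliding boundary condition}, Ast\'erisque \textbf{411} (2019).

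\bibitem[DP]{DP} G. David and H. Pourmohammad, \emph{An optimal partition problem for the localization of eigenfunctions}, Calc. Var. Partial Differential Equations (2022).

\bibitem[DS1]{DS1} G. David and S. Semmes, \emph{Singular integrals and rectifiable sets in $\rn$: Au-del\`a des graphes lipschitziens}, Ast\'erisque \textbf{193} (1991).

\bibitem[DS2]{DS2} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Math. Surveys Monogr. 38, Amer. Math. Soc., 1993.

\bibitem[DS3]{DS3} G. David and S. Semmes, \emph{Quasiminimal surfaces of codimension 1 and John domains}, Pacific J. Math. \textbf{183} (1998), 213--277.

\bibitem[DS4]{DS4} G. David and S. Semmes, \emph{Uniform rectifiability and quasiminimizing sets of arbitrary codimension}, Mem. Amer. Math. Soc. \textbf{144} (2000), no. 687.

\bibitem[Fe]{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

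\bibitem[Fl]{Fl} W. H. Fleming, \emph{Flat chains over a finite coefficient group}, Trans. Amer. Math. Soc. \textbf{121} (1966), 160--186.

\bibitem[HVV]{HVV} M. Hyde, M. Villa and I. Y. Violo, \emph{Any uniformly rectifiable set is contained in a set with Poincar\'e inequality}, arXiv:2611.03153.

\bibitem[LT]{LT} C. Labourie and Y. Teplitskaya, \emph{Optimal regularity for quasiminimal sets of codimension one in $\re^2$ and $\re^3$}, arXiv:2411.07210.

\bibitem[W1]{W1} B. White, \emph{The deformation theorem for flat chains}, Acta Math. \textbf{183} (1999), 255--271.

\bibitem[W2]{W2} B. White, \emph{Rectifiability of flat chains}, Ann. of Math. \textbf{150} (1999), 165--184.

\bibitem[Y]{Y} R. Young, \emph{Quantitative nonorientability of embedded cycles}, Geom. Funct. Anal. \textbf{28} (2018).

\end{thebibliography}

\end{document}
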